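\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{cory}{Corollary}[subsection]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Closed Minimal Surfaces of Negative Curvature:\\ Existence in the 4-Sphere and in Every Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Abstract.}\end{center}
{\small
In this paper we determine which round spheres contain a closed minimal surface of negative Gauss curvature. Yau asked whether any sphere does. The 3-sphere does not, and Ancona, Labourie, Roig Sanchis and Toulisse recently found examples in spheres of large dimension. We prove that $S^n$ contains such a surface if and only if $n\geq 4$. Our surfaces are embedded and linearly full, and in $S^4$ they occur in every sufficiently large genus. They consist of copies of the Clifford torus, displaced orthogonally to its 3-sphere and joined by small necks. The sign of the curvature is read off the lift of the surface to a 4-symmetric twistor space: the curvature is negative exactly where the vertical part of the derivative of this lift is larger than its horizontal part.
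}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection{The problem}

The Gauss curvature of a minimal surface of the unit sphere $S^n$ is $K=1-\frac12|\mathrm{II}|^2$, where $\mathrm{II}$ is the second fundamental form. On a closed surface of genus at least 2 it is negative on average. Problem 101 of Yau's list \cite{Ya} asks whether it can be negative at every point.

In $S^3$ it cannot, because there are umbilics \cite{La}. It is never a negative constant, in any dimension and even locally \cite{Br}. Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT}, building on work of Song \cite{So}, answered Yau's question positively for all sufficiently large $n$. Their method needs the dimension to tend to infinity, and it leaves open in which dimensions the answer is positive.

\subsection{The result}

\begin{thm}\label{main}
Let $n\geq4$. For every sufficiently large integer $N$ there is a closed, connected, orientable, embedded and linearly full minimal surface in $S^n$, of genus
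$$1+2^{n-4}(n-3)N,$$
whose Gauss curvature is negative at every point. Its area tends to $2^{n-2}\pi^2$ as $N\to\infty$.
\end{thm}

Together with the obstruction in $S^3$ (corollary~\ref{S3}), this gives the complete answer.

\begin{cory}
The sphere $S^n$ contains a closed minimal surface of negative curvature if and only if $n\geq4$. The sphere $S^4$ contains an embedded one of every sufficiently large genus.
\end{cory}

\subsection{In the twistor space}

Khemar \cite{Kh} studies elliptic integrable systems by realising $k$-symmetric spaces as twistor spaces of isometries of finite order, and by splitting the equations into a horizontal and a vertical part. A similar splitting applies to the lift of a minimal surface by an isometry of order 4. Then $1-K$ is the ratio of the vertical to the horizontal energy density of the lift.

The vertical part is a holomorphic section of a bundle of rank $n-2$. For $n=3$ it must vanish somewhere. For $n\geq4$ it has room to avoid zero, and we arrange for it to have two orthogonal components.

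$\bullet$ The first component is inherited from the Clifford torus, on which the ratio is exactly 1. It grows when the torus is moved into a smaller parallel 3-sphere.

$\bullet$ The second component is produced by the necks. Being orthogonal to the first, it cannot cancel it.

The vertical part is conformally invariant. We can therefore compute it in the product of $S^3$ with a hyperbolic space, where the two components separate.

\subsection{The construction}

We solve the harmonic map equation on a flat torus with small round holes, with free boundary conditions (section~\ref{s2}). A count of zeros of the Hopf differential shows that the solution is conformal. We then estimate the vertical part of its lift (section~\ref{s3}). Finally we close the periods and reflect in coordinate hyperplanes (section~\ref{s4}). The existence proof uses elliptic estimates and no loop groups.

\subsection{Related subjects and works}

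Closed minimal surfaces with $K\leq0$ were already considered by Chen \cite{Ch}. For an account of constructions in spheres of high dimension, see the introduction of \cite{Ca}. Joining copies of the Clifford torus by a lattice of catenoidal necks is an idea of Kapouleas and Yang \cite{KY}, extended by Wiygul \cite{Wi}. Their surfaces lie in $S^3$ and so have points where $K=1$.

\emph{What is new here.} We displace the copies in directions orthogonal to $S^3$, and we prove that this makes the curvature negative everywhere. To our knowledge these are the first closed examples in $S^4$, or in any specified low dimension.

\section*{Notations and conventions}
\addcontentsline{toc}{section}{Notations and conventions}

$\bullet$ We fix $n\geq4$ and set $m=n-3$, so that $\R^{n+1}=\C^2\oplus\R^m$. The coordinates of $\R^m$ are $y_l$, $l\in\Z_m$.

\noindent$\bullet$ On a domain of $\C=\R^2$, the symbols $\nabla$ and $\Delta$ denote the flat gradient and Laplacian, and $\partial=\partial/\partial z$.

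\noindent$\bullet$ A dot denotes the complex bilinear extension of a Euclidean product. Norms of complex vectors are Hermitian, with one exception stated in \S\ref{unknowns}.

\noindent$\bullet$ The letter $C$ denotes a positive constant, which may change from line to line.

\noindent$\bullet$ Statements are numbered by subsection and equations by section. A list of symbols is given at the end.

\section{Twistor lifts and the Gauss curvature}\label{s1}

\subsection{The lift and its vertical part}

Let $\mathcal Z$ be the bundle of oriented planes $\Pi\subset T_xS^n$. We identify $(x,\Pi)$ with the isometry $J$ of $\R^{n+1}$ which fixes $x$, turns $\Pi$ through a right angle, and is $-\mathrm{Id}$ on the orthogonal complement of both. Conjugation by $J$ makes
$$\mathcal Z=SO(n+1)/\big(SO(2)\times SO(n-2)\big)$$
a 4-symmetric space. An oriented plane is the same thing as a null line in $T_xS^n\otimes\C$. So the fibre is a complex quadric, and the bundle depends only on the conformal structure of $S^n$.

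A conformal immersion $f$ lifts to $\mathcal Z$ by its tangent plane, that is, by the null line spanned by $p=\partial f$. It is minimal exactly when this lift solves the first elliptic integrable system of $\mathcal Z$ \cite{Bu,Kh}.

Suppose that on an open set containing the image of $f$ the round metric is $c\,d\hat s^2$, with $c>0$. Let $r$ be the covariant derivative of $p$ along $\partial$ for $d\hat s^2$, and let $r^\perp$ be its part Hermitian-orthogonal to $p$. The derivative of the lift along $\partial$ has horizontal part $p$ and vertical part $p\mapsto r^\perp$.

\begin{prop}\label{gauss}
If $f$ is a conformal minimal immersion into $S^n$, then, with norms taken in $d\hat s^2$,
$$1-K=\frac{|r^\perp|^2}{c\,|p|^4}.$$
\end{prop}

\proof Suppose first that $c=1$. From $p\cdot p=0$ we get $r\cdot p=0$, so $r$ is Hermitian-orthogonal to $\bar p$. Hence $r^\perp=\mathrm{II}(\partial,\partial)$. As $\mathrm{II}$ is trace free, $|r^\perp|^2=\frac12|\mathrm{II}|^2|p|^4$, and the formula is the Gauss equation.

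A conformal change of metric adds to $r$ a multiple of $p$ and a term proportional to $p\cdot p=0$. So $r^\perp$ is unchanged, and only the norms are rescaled. \qed

\begin{cory}\label{S3}
A closed minimal surface of $S^3$ does not have $K<0$ everywhere.
\end{cory}

\proof Otherwise its orientable cover has genus $\gamma\geq2$. By the Codazzi equation, the normal component of $r^\perp dz^2$ is a holomorphic quadratic differential. It has a zero since $4\gamma-4>0$, and $K=1$ there. \qed

We shall use an affine chart of the fibre. Choose vector fields $E_1,E_2$, orthonormal for $d\hat s^2$, and write $p=(p_1,p_2,p')$ and $r=(r_1,r_2,r')$, where $p'$ and $r'$ are orthogonal to $E_1,E_2$. Where $P=p_1+ip_2$ does not vanish, set
\begin{equation}\label{chart}
g=\frac{p'}{P},\qquad G=\frac{2}{P^2}\big(r'-(r_1+ir_2)\,g\big).
\end{equation}
Thus $g$ is the fibre coordinate of the lift, and $G$ is its vertical derivative multiplied by $2/P$. The equation $p\cdot p=0$ reads
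\begin{equation}\label{null}
p_1-ip_2=-P\,(g\cdot g).
\end{equation}

\begin{lemma}\label{lower}
We have $\displaystyle 1-K\geq\frac{|G|^2}{c\,(1+|g|^2)^6}$.
\end{lemma}

\proof By \eqref{null},
$$|p|^2=\tfrac12|P|^2\big(1+|g\cdot g|^2+2|g|^2\big)\leq\tfrac12|P|^2(1+|g|^2)^2.$$
The linear map $r\mapsto r'-(r_1+ir_2)g$ kills $p$, and its norm is at most $(1+2|g|^2)^{1/2}\leq1+|g|^2$. Hence $\frac12|P|^2|G|\leq(1+|g|^2)|r^\perp|$. Now apply proposition~\ref{gauss}. \qed

\subsection{Around the Clifford torus}

For $X=(X_1,X_2)\in\R^2$, $|\chi|<\pi/4$ and $y\in\R^m$ with $|y|<1$, put
$$a_1=1-\sin2\chi,\qquad a_2=1+\sin2\chi,\qquad c=1-|y|^2,$$
\begin{equation}\label{coord}
f=\Big(\sqrt{ca_1/2}\;e^{i\sqrt2X_1},\ \sqrt{ca_2/2}\;e^{i\sqrt2X_2},\ y\Big)\in S^n.
\end{equation}
With $X$ taken modulo $\sqrt2\pi\Z^2$, these are coordinates near the Clifford torus $\{\chi=0,\ y=0\}$. The round metric is $c\,d\hat s^2$, where
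$$d\hat s^2=\big(a_1dX_1^2+a_2dX_2^2+d\chi^2\big)+\Big(\frac{|dy|^2}{c}+\frac{(y\cdot dy)^2}{c^2}\Big).$$
This is the product of the round $S^3$ with the Klein model of hyperbolic $m$-space.

A map $f$ of the form \eqref{coord} is harmonic if and only if
\begin{align}
&\Delta X_j+\nabla\log(ca_j)\cdot\nabla X_j=0,\qquad j=1,2,\label{HX}\\
&\Delta\chi+\nabla\log c\cdot\nabla\chi=\cos2\chi\,\big(|\nabla X_2|^2-|\nabla X_1|^2\big),\label{Hchi}\\
&\Delta y=-|df|^2y,\label{Hy}
\end{align}
where
$$|df|^2=|\nabla y|^2+\frac{|\nabla c|^2}{4c}+c\big(|\nabla\chi|^2+a_1|\nabla X_1|^2+a_2|\nabla X_2|^2\big).$$
Indeed, these equations say that $\Delta f+|df|^2f$ is orthogonal to the coordinate vectors of $X_1,X_2,\chi$ and to $\R^m$. It is always orthogonal to $f$, and together these directions span $\R^{n+1}$.

Take $E_j=a_j^{-1/2}\partial_{X_j}$ for $j=1,2$, and $E_3=\partial_\chi$. Denote hyperbolic components by the index $H$, so that $p'=(p_3,p_H)$. Put $b_1=\cos2\chi/a_1$ and $b_2=-\cos2\chi/a_2$. The Christoffel symbols of the two factors give
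\begin{equation}\label{pr}
\begin{aligned}
p_j&=\sqrt{a_j}\,\partial X_j,&\qquad r_j&=\partial p_j-b_jp_jp_3\quad(j=1,2),\\
p_3&=\partial\chi,& r_3&=\partial p_3+b_1p_1^2+b_2p_2^2,\\
p_H&=\partial y,& r_H&=\partial^2y+2c^{-1}(y\cdot\partial y)\,\partial y.
\end{aligned}
\end{equation}
On the Clifford torus $g=0$, $G_3=1$ and $G_H=0$, so lemma~\ref{lower} is an equality there.

\subsection{Bibliographical remarks and summary}

This section is classical in substance. The lift is that of Burstall \cite{Bu}, placed in the general framework of \cite{Kh}. For $n=4$ it combines the two twistor lifts of Eells and Salamon \cite{ES}. The chart \eqref{chart} is the usual one for the generalized Gauss map \cite{HO}. What we keep for later is lemma~\ref{lower} and the formulas \eqref{pr}.

\section{Minimal surfaces with free boundary}\label{s2}

\subsection{Perforated tori and linear estimates}

Fix a compact set $\mathcal M\subset SL_2(\R)$. All constants will be uniform in $M\in\mathcal M$ and in the small parameter $\eps>0$. Set
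$$L=\log(1/\eps),\qquad \Lambda=M\Z^2,\qquad \Lambda_0=M(m\Z\times\Z),\qquad \omega=M(1,0),\qquad z_1=\omega/2.$$
Let $\rho$ be the distance to $\Lambda$. Near a point of $\Lambda$ we use polar coordinates $(\rho,\theta)$ centred at that point. Put
$$\tilde\Omega=\{\rho\geq\eps\},\qquad\Omega=\tilde\Omega/\Lambda,\qquad\Omega_0=\tilde\Omega/\Lambda_0.$$
A boundary circle has \emph{colour} $l\in\Z_m$ if its centre lies in $\Lambda_0+l\omega$. The words even and odd refer to $z\mapsto-z$.

Choose $\rho_1\in(0,1)$ such that the nonzero vectors of all these lattices have length at least $4\rho_1$. Let $\eta(\rho)$ be a smooth cutoff, equal to 1 for $\rho\leq\rho_1/2$ and to 0 for $\rho\geq\rho_1$. Let $\eta_0$ be equal to $\eta$ near $\Lambda_0$, and to 0 elsewhere. Note that $\eta=0$ near $z_1$.

We use the scaled H\"older norms
$$\|\phi\|_{k,\nu}=\sup_{z\in\tilde\Omega}\ \rho(z)^{-\nu}\,\big\|\zeta\mapsto\phi(z+\rho(z)\zeta)\big\|_{C^{k,1/2}},$$
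the last norm being taken over those $|\zeta|\leq\frac12$ for which $z+\rho(z)\zeta\in\tilde\Omega$. We write $\phi=O_k(b\rho^\nu)$ when $\|\phi\|_{k,\nu}\leq Cb$. Such bounds can be multiplied, and a derivative lowers both $k$ and $\nu$ by one.

\begin{lemma}\label{linear}
\emph{(i)} Let $\int_{\Omega_0}\phi=0$. Let $u$ solve $\Delta u=\phi$ on $\Omega_0$, with $u=0$ on the circle of colour $0$ and $\partial_\rho u=0$ on the other circles. Then $\|\nabla u\|_{1,0}\leq C\|\phi\|_{0,0}$.

\emph{(ii)} Let $\int_\Omega\phi=0$. Let $u$ solve $\Delta u=\phi$ on $\Omega$, with $\partial_\rho u=0$ on $\partial\Omega$ and $u(z_1)=0$. Then $\|u\|_{2,0}\leq C\|\phi\|_{0,-1}$.

In both cases $u$ exists, is unique, and is even or odd if $\phi$ is.
\end{lemma}

\proof Existence and uniqueness are standard, and uniqueness gives the parity. Normalise the norm of $\phi$ to be 1. We extend functions harmonically into the holes. By scale invariance, this multiplies their Dirichlet energy by at most a constant.

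(i) Extend $\phi$ by zero, and solve $\Delta u_0=\phi$ on $\C/\Lambda_0$ with $u_0(0)=0$. Then $|\nabla u_0|\leq C$. Cutting off $u_0$ in $\{|z|\leq2\eps\}$ gives a function $u_1$ which vanishes on the circle of colour 0 and satisfies $\|\nabla(u_1-u_0)\|_{L^2}\leq C\eps$. Test the equations for $u$ and for $u_0$ against $\varphi=u-u_1$. We obtain
$$\int_{\Omega_0}|\nabla\varphi|^2=\int_{\Omega_0}\nabla(u_0-u_1)\cdot\nabla\varphi+\int_{\text{holes}}\nabla u_0\cdot\nabla\varphi\leq C\eps\|\nabla\varphi\|_{L^2(\Omega_0)}.$$
Hence $\|\nabla(u-u_0)\|_{L^2(\Omega_0)}\leq C\eps$. So $\|\nabla u\|_{L^2}\leq C\rho(z)$ on the part of $\tilde\Omega$ within distance $\frac34\rho(z)$ of any point $z$. The interior and boundary Schauder estimates \cite{GT}, at the scale $\rho(z)$, give the claim.

(ii) We have $\|\phi\|_{L^{3/2}}\leq C$. By the extension above, the Sobolev--Poincar\'e inequality holds on $\Omega$ with a uniform constant. Testing the equation against $u$ minus a suitable constant gives $\|\nabla u\|_{L^2}\leq C$. The scaled Schauder estimates then give $\nabla u=O_1(\rho^{-1})$.

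In particular, $u$ has bounded oscillation on $\{\rho\geq\rho_1\}$ and on each circle $\rho=\mathrm{const}\leq\rho_1$. Its mean $\bar u(\rho)$ over such a circle satisfies
$$2\pi\rho\,\bar u'(\rho)=\int_{\eps\leq|z|\leq\rho}\phi=O(\rho).$$
So $\bar u$ also has bounded oscillation, and $|u|\leq C$. \qed

\subsection{The unknowns}\label{unknowns}

Our unknown is $\xi=(u,Y,\beta,\psi,\delta,t)$, where:

$\bullet$ $u$ is an even function on $\Omega_0$ with the boundary conditions of lemma~\ref{linear}(i);

$\bullet$ $Y=(Y_1,Y_2)$ is odd on $\Omega$, $\psi$ is even on $\Omega$, and both satisfy the conditions of lemma~\ref{linear}(ii) on $\partial\Omega$ and at $z_1$;

$\bullet$ $\beta,\delta,t$ are numbers.

\noindent Let $Z^0=z+\eps^2\eta\,e^{i\theta}/\rho$, regarded as a map to $\R^2$. We define $f$ by \eqref{coord}, with
\begin{equation}\label{ansatz}
\begin{aligned}
y_l(z)&=t\delta\eps\,v(z-l\omega),\qquad v=L+\eta_0\log\rho+u,\\
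\chi&=\eps^2\big(\beta-\delta^2\eta\cos2\theta+L^{-1/2}\psi\big),\\
X&=\delta Z,\qquad Z=TZ^0+\eps^2Y.
\end{aligned}
\end{equation}
Here $T$ is the constant $2\times2$ matrix
\begin{equation}\label{T}
T=\Big[\diag\big(a_1^{-1/2},a_2^{-1/2}\big)\big(I-\delta^{-2}c^{-1}\,dy^{\top}dy\big)^{1/2}-\eps^2dY\Big]_{z=z_1}.
\end{equation}

These formulas have two consequences. First, $X$ is odd and $X(z+\lambda)=X(z)+\delta T\lambda$ for $\lambda\in\Lambda$. The functions $\chi$ and $c$ are even and $\Lambda$-periodic. The $y_l$ are permuted by $\Lambda$ and by $z\mapsto-z$. So these motions of the domain change $f$ by isometries of $S^n$.

Second, on each circle of colour $l$,
\begin{equation}\label{free}
y_l=0,\qquad\partial_\rho y_{l'}=0\ \ (l'\neq l),\qquad\partial_\rho X=0,\qquad\partial_\rho\chi=0.
\end{equation}

Let $R$ be a large number, and let $\mathcal B$ be the product of the open balls
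$$\|\nabla u\|_{1,0}<R,\quad\|Y\|_{2,0}<R^2,\quad|\beta|<R^3,\quad\|\psi\|_{2,0}<1,\quad\big|\delta\sqrt{mL/\pi}-1\big|<\tfrac1{10},\quad|t-2|<\tfrac1{10}.$$
For the fixed point argument we let all the unknowns be complex. In the formulas defining the equations, $|\cdot|^2$ then means a sum of squares without conjugation, so that these formulas are holomorphic in $\xi$.

Until $R$ is chosen, all constants are independent of $R$, provided that $\eps$ is small in terms of $R$. On $\mathcal B$ we read off from \eqref{ansatz} and \eqref{T}:
\begin{equation}\label{sizes}
\begin{gathered}
v=O_2(L),\qquad\nabla v=O_1(\rho^{-1})+O_1(R),\qquad y=O_2(L^{1/2}\eps),\qquad\nabla c=O_1(R\eps^2/\rho),\\
\chi=O_2(R^3\eps^2),\qquad\nabla\chi=O_1(L^{-1/2}\eps^2/\rho),\qquad T=I+\eps^2\beta\,\diag(1,-1)+O(R^2\eps^2),\\
dZ^0=I+O_1(\eps^2/\rho^2),\qquad\Delta Z^0=O_0(\eps^2),\qquad dZ=T\,dZ^0+O_1(R^2\eps^2/\rho)=O_1(1).
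\end{gathered}
\end{equation}

Define $W=\delta^{-2}|df|^2$, and define $\Phi=(\Phi_1,\Phi_2)$ and $\Psi$ by
\begin{align*}
\eps^2\Phi_j&=-(T\Delta Z^0)_j-\nabla\log(ca_j)\cdot\nabla Z_j,\\
\eps^2(\Psi-4\beta)&=\cos2\chi\,\big(|\nabla Z_2|^2-|\nabla Z_1|^2\big)+\eps^2\Delta(\eta\cos2\theta)-\delta^{-2}\nabla\log c\cdot\nabla\chi.
\end{align*}
These are functions on $\Omega$. The map $\Phi$ is odd, while $W$ and $\Psi$ are even. The equations \eqref{HX}, \eqref{Hchi} and \eqref{Hy} become respectively
\begin{equation}\label{system}
\Delta Y=\Phi,\qquad\Delta\psi=L^{1/2}\delta^2(\Psi-4\beta),\qquad\Delta u=-\Delta(\eta_0\log\rho)-\delta^2Wv.
\end{equation}

\begin{lemma}\label{sources}
On $\mathcal B$ we have $W=2+O_0(\eps/\rho)$, $\Phi=O_0(R/\rho)$ and $\Psi=O_0(R^2/\rho)$.
\end{lemma}

\proof The first two bounds follow directly from \eqref{sizes} and $\eps\leq\rho\leq C$. For the third, \eqref{sizes} gives
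$$|\nabla Z_2|^2-|\nabla Z_1|^2=|\nabla Z^0_2|^2-|\nabla Z^0_1|^2-4\eps^2\beta+O_0(R^2\eps^2/\rho).$$
Near the hole centred at 0 we have $Z^0_1+iZ^0_2=z+\eps^2/\bar z$, and therefore
$$|\nabla Z^0_2|^2-|\nabla Z^0_1|^2=4\eps^2\rho^{-2}\cos2\theta=-\eps^2\Delta\cos2\theta.$$
Where $\eta\neq1$, both $|\nabla Z^0_2|^2-|\nabla Z^0_1|^2$ and $\eps^2\Delta(\eta\cos2\theta)$ are $O_0(\eps^2)$. Finally, $\cos2\chi-1=O_0(R^6\eps^4)$ and $\delta^{-2}\nabla\log c\cdot\nabla\chi=O_0(RL^{1/2}\eps^3/\rho)$. \qed

\subsection{The fixed point}

We use the theorem of Earle and Hamilton \cite{EH}. It states that a holomorphic self-map of a bounded domain of a complex Banach space has exactly one fixed point if its image lies at positive distance from the complement of the domain.

\begin{prop}\label{existence}
For a suitable $R$ and all sufficiently small $\eps$, there is a real $\xi\in\mathcal B$ for which $f$ is harmonic and
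\begin{equation}\label{balance}
\int_{|z|=\eps}\big(\eps^2|f_\rho|^2-|f_\theta|^2\big)\,d\theta=0.
\end{equation}
The number $\delta$ and the matrix $T$ depend continuously on $(\eps,M)$, and
\begin{equation}\label{deltaT}
\frac{\pi}{m\delta^2}=L+O(1),\qquad T=I+O(\eps^2).
\end{equation}
\end{prop}

\proof We define a map $\xi\mapsto\xi'$. First set
$$\delta'^2=\frac{2\pi}{\int_{\Omega_0}Wv},\qquad 4\beta'=\frac{\int_\Omega\Psi}{\int_\Omega1},\qquad t'^2=\frac{\int_{|z|=\eps}|f_\theta|^2d\theta}{\delta^2\eps^4\int_{|z|=\eps}v_\rho^2\,d\theta},$$
where $\delta'$ and $t'$ are the square roots with positive real part. Then let $Y',\psi',u'$ be the solutions, given by lemma~\ref{linear}, of
$$\Delta Y'=\Phi,\qquad\Delta\psi'=L^{1/2}\delta^2(\Psi-4\beta'),\qquad\Delta u'=-\Delta(\eta_0\log\rho)-\delta'^2Wv.$$
The three right hand sides have integral zero. This holds for the first because $\Phi$ is odd, for the second by the choice of $\beta'$, and for the third because $\int_{\Omega_0}\Delta(\eta_0\log\rho)=-2\pi$.

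By lemma~\ref{sources}, $\int_{\Omega_0}Wv=2mL+O(R)$. Hence $\pi/(m\delta'^2)=L+O(R)$ and $\delta'^2Wv=O_0(1)$. Lemmas~\ref{linear} and \ref{sources} now give
$$\|\nabla u'\|_{1,0}\leq C,\qquad\|Y'\|_{2,0}\leq CR,\qquad|\beta'|\leq CR^2,\qquad\|\psi'\|_{2,0}\leq CR^2L^{-1/2}.$$

On the circle $|z|=\eps$ we have $Z^0=2\eps e^{i\theta}$, $y_0=0$ and $\partial_\theta y_l=O(R\delta\eps^2)$ for $l\neq0$. With \eqref{sizes} this gives
$$|f_\theta|^2=4\delta^2\eps^2\big(1+O(R^2\eps)\big),\qquad\eps v_\rho=1+O(R\eps).$$
So $t'=2+O(R^2\eps)$.

Choose $R$ large, and then $\eps$ small. The map $\xi\mapsto\xi'$ is holomorphic, and it sends $\mathcal B$ into the product of the concentric balls of half the radii. It therefore has a unique fixed point. This point is real, because the map commutes with complex conjugation. From now on $R$ is fixed and absorbed into the constants.

The fixed point satisfies \eqref{system} and \eqref{deltaT}. By \eqref{free}, on $|z|=\eps$ the only nonzero component of $f_\rho$ is $\partial_\rho y_0=t\delta\eps v_\rho$. So the equation $t'=t$ is \eqref{balance}.

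For continuity, let $(\eps_j,M_j)\to(\eps,M)$, and identify the domains by diffeomorphisms converging smoothly to the identity. By the Arzel\`a--Ascoli theorem, every subsequence of the fixed points has a further subsequence converging in $C^2$. The limit lies in $\mathcal B$, since the fixed points lie in the balls of half the radii. It satisfies the same equations, so it is the fixed point for $(\eps,M)$. \qed

\subsection{Conformality}

\begin{prop}\label{conformal}
The map $f$ of proposition~\ref{existence} is conformal.
\end{prop}

\proof The function $q=\partial f\cdot\partial f$ is holomorphic, because $f$ is harmonic. By \S\ref{unknowns} it is even and $\Lambda$-periodic. On $|z|=\eps$ the vectors $f_\rho$ and $f_\theta$ are orthogonal, by \eqref{free}. Hence on this circle
$$4z^2q=\eps^2|f_\rho|^2-|f_\theta|^2$$
is real. By Schwarz reflection, $q\,dz^2$ extends holomorphically to the double of $\Omega$, a closed Riemann surface of genus 2. If $q\not\equiv0$, this extension has exactly four zeros, counted with multiplicity.

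The point $z_1\in\Omega$ is fixed by $z\mapsto-z$, so $d\chi$ and $dc$ vanish there. Also $dZ(z_1)=T+\eps^2dY(z_1)$. By \eqref{T}, the metric induced by $f$ at $z_1$ is
$$dy^\top dy+c\,\delta^2\,dZ^\top\diag(a_1,a_2)\,dZ=c\,\delta^2I.$$
Thus $q(z_1)=0$, and this zero is at least double since $q$ is even. Together with its mirror image it accounts for all four zeros.

So the real function $z^2q$ has no zero on $|z|=\eps$. This contradicts \eqref{balance}. Therefore $q\equiv0$. \qed

\subsection{Bibliographical remarks and summary}

For each small $\eps$ and each $M\in\mathcal M$ we have obtained a conformal harmonic map $f\colon\tilde\Omega\to S^n$ satisfying \eqref{free}. Solving first for a harmonic map, and then adjusting finitely many parameters to remove its Hopf differential, goes back to the work of Douglas and Courant on the Plateau problem. The first relation in \eqref{deltaT} makes the necks exponentially small. It plays the part of the balancing condition of \cite{KY}.

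\section{The sign of the curvature}\label{s3}

\subsection{The vertical part of the lift}

\begin{thm}\label{curvature}
For small $\eps$, the map $f$ of proposition~\ref{existence} is a minimal immersion, and on all of $\tilde\Omega$
$$K\leq-\frac{L\eps^2}{C\rho^4}.$$
\end{thm}

\proof Put $\mu=\eps^2/\rho^2$, so that $\eps^2\leq C\mu$ and $\mu\leq1$. Recall that $\delta$ is comparable to $L^{-1/2}$.

We have $\partial(Z^0_1+iZ^0_2)=1+O_1(\eps^2)$. So \eqref{pr}, \eqref{sizes} and \eqref{deltaT} give
$$P=\delta\big(1+O_1(\eps)\big),\qquad p_1,p_2=O(\delta),\qquad p_3=O_1(\delta\eps^2/\rho),\qquad p_H=O_1(\delta\eps/\rho).$$
In particular $P\neq0$, so $f$ is an immersion. Moreover
$$|g|^2\leq C\mu,\qquad r_1+ir_2=O(\delta\eps/\rho),\qquad(r_1+ir_2)\,g=O(\delta\mu).$$
Since $c^{-1}\geq1+|y|^2$, lemma~\ref{lower} gives
\begin{equation}\label{split}
(1+C\mu)(1-K)\geq(1+|y|^2)\big(|G_3|^2+|G_H|^2\big).
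\end{equation}
We estimate the two components of $G$ separately.

\emph{The spherical component.} We have $b_1=1+O(\eps^2)$ and $b_2=-1+O(\eps^2)$. By \eqref{null},
$$p_1^2-p_2^2=\tfrac12P^2\big(1+(g\cdot g)^2\big).$$
As $\partial p_3=O(\delta\mu)$, it follows that $r_3=\frac12P^2+O(\delta\mu)$. Hence $G_3=1+O(\mu/\delta)$, and
$$|G_3|^2\geq2|G_3|-1\geq1-CL^{1/2}\mu.$$
Inserting this in \eqref{split}, we obtain
\begin{equation}\label{gain}
(1+C\mu)(-K)\geq|y|^2+|G_H|^2-CL^{1/2}\mu.
\end{equation}

\emph{The hyperbolic component.} By \eqref{chart} and \eqref{pr},
$$\tfrac12P^2G_H=\partial^2y+O(\delta\mu).$$
Near a hole of colour $l$ with centre $\lambda$, we have $y_l=t\delta\eps\big(\log(\rho/\eps)+u(z-l\omega)\big)$ with $\nabla u=O_1(1)$. Therefore
$$\partial^2y_l=-\frac{t\delta\eps}{2(z-\lambda)^2}\big(1+O(\rho)\big).$$
The error $O(\delta\mu)$ is smaller than this by a factor $O(\eps)$, and the Klein metric dominates the Euclidean one. So there is $\rho_0>0$, independent of $\eps$, such that
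$$|G_H|^2\geq\frac{\eps^2}{C\delta^2\rho^4}\geq\frac{L\eps^2}{C\rho^4}\qquad\text{for }\rho\leq\rho_0.$$

\emph{Away from the necks.} For $\rho\geq\rho_0$ we have $v\geq L/2$. Hence
$$|y|^2\geq\frac{\delta^2\eps^2L^2}{C}\geq\frac{L\eps^2}{C\rho^4}.$$

In both regions, the positive terms of \eqref{gain} are at least $L\eps^2\rho^{-4}/C$. The negative term is at most $CL^{1/2}\eps^2\rho^{-4}$ in absolute value. The theorem follows for $L$ large. \qed

\subsection{Bibliographical remarks and summary}

The two positive terms in \eqref{gain} are both needed. The term $|G_H|^2$ dominates near the necks, but it may vanish between them. There the term $|y|^2$, which comes from the conformal factor in proposition~\ref{gauss}, takes over. Nothing similar is possible for the doublings of \cite{KY,Wi}, whose normal bundle has rank one.

\section{Closed surfaces}\label{s4}

\subsection{The periods}

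Given $N$, write $N=ab+e$ with $a=\lfloor\sqrt N\rfloor$ and $0\leq e<a$. The integer matrix
$$B=\begin{pmatrix}a&-e\\1&b\end{pmatrix}$$
has determinant $N$ and entries of size $O(\sqrt N)$. Write
$$\sqrt2\pi\,B^{-1}\diag(m,1)^{-1}=\delta_NM_N,\qquad\delta_N>0,\quad M_N\in SL_2(\R).$$
Then $\delta_N^2=2\pi^2/(mN)$, and the matrices $M_N$ are bounded. Let $\mathcal M$ be a compact set containing $e^AM_N$ for all $N$ and all $A\in\mathfrak{sl}_2(\R)$ with $|A|\leq\frac1{10}$.

\begin{lemma}\label{periods}
For every large $N$ there are $M\in\mathcal M$ and $\eps$, with $L=N/2\pi+O(1)$, such that $\delta\,TM=\delta_NM_N$.
\end{lemma}

\proof For $M=e^AM_N$, write $\delta\,TM=\hat\delta\,e^{\hat A}M_N$, with $\hat\delta>0$ and $\hat A\in\mathfrak{sl}_2(\R)$ close to $A$. By proposition~\ref{existence}, the map
$$(L,A)\longmapsto\Big(\frac{\pi}{m\hat\delta^2},\ \hat A\Big)$$
is continuous. It differs from the identity by at most a constant $C_0$ in the first component, and by $O(\eps^2)$ in the second.

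Restrict it to the convex set $\{|L-N/2\pi|\leq C_0,\ |A|\leq\frac1{10}\}$. By Brouwer's theorem it takes the value $(N/2\pi,0)$. Since $\pi/(m\delta_N^2)=N/2\pi$, this is the claim. \qed

We fix these values of $M$ and $\eps$. The lattice $\Lambda_1=M\,\diag(m,1)\,B\,\Z^2$ has index $N$ in $\Lambda_0$, and $\delta\,T\Lambda_1=\sqrt2\pi\Z^2$. So $f$ descends to
$$\Sigma^+=\tilde\Omega/\Lambda_1,$$
which is a torus with $N$ holes of each of the $m$ colours.

\subsection{Embeddedness and reflection}

\begin{lemma}\label{embedded}
For large $N$, the map $f$ is injective on $\Sigma^+$. Each $y_l$ is positive except on the circles of colour $l$.
\end{lemma}

\proof In a fixed neighbourhood of a hole of colour 0 we have $v_\rho\geq\rho^{-1}-C>0$, and $v=0$ on the boundary circle. Outside these neighbourhoods $v\geq L-C>0$. This proves the second statement.

Suppose that $f(z)=f(z')$ with $z,z'\in\tilde\Omega$. After translating $z'$ by an element of $\Lambda_1$, we may assume that $Z(z)=Z(z')$ and $y(z)=y(z')$. The map $\tilde Z=T^{-1}Z$ satisfies
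$$\tilde Z=z+O(\eps^2/\rho),\qquad d\tilde Z=I+O(\eps^2/\rho^2).$$
In particular $|z-z'|\leq C\eps$.

Suppose that $\rho(z)\geq C_1\eps$, with $C_1$ a large constant. Then the segment from $z$ to $z'$ lies in $\tilde\Omega$, and $|d\tilde Z-I|<\frac12$ on it. So $z=z'$.

Otherwise both points lie in an annulus $\eps\leq|z-\lambda|\leq C_2\eps$ around one hole, of colour $l$ say. In the variable $\zeta=(z-\lambda)/\eps$, the map
$$\Big(\frac{\tilde Z-\lambda}{\eps},\ \frac{y_l}{t\delta\eps}\Big)$$
is $O(\eps)$-close in $C^1$ to $(\zeta+1/\bar\zeta,\ \log|\zeta|)$. This limit is an embedding of the compact annulus $1\leq|\zeta|\leq C_2$ as part of a catenoid. So the map is injective for small $\eps$, and again $z=z'$. \qed

\noindent\textbf{Proof of theorem~\ref{main}. }
Take $2^m$ copies of $\Sigma^+$, indexed by $\sigma\in\{\pm1\}^m$. When $\sigma$ and $\sigma'$ differ only in the place $l$, glue the two copies along their circles of colour $l$. The resulting surface $\Sigma$ is closed and connected. It is oriented by giving the copy $\sigma$ the sign $\prod_l\sigma_l$. Its Euler characteristic is $-2^mmN$, so its genus is
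$$1+2^{m-1}mN=1+2^{n-4}(n-3)N.$$

On the copy $\sigma$, define $F$ to be $f$ with each $y_l$ replaced by $\sigma_ly_l$. Give $\Sigma$ the conformal structure obtained by reflection in the boundary circles. By \eqref{free}, $F$ is $C^1$ across these circles. It is therefore a $C^1$ weak solution of the harmonic map equation, and hence smooth. By proposition~\ref{conformal} and theorem~\ref{curvature}, $F$ is a minimal immersion with $K<0$ everywhere.

Suppose that two points have the same image under $F$. Their coordinates $|y_l|$ agree, so by lemma~\ref{embedded} they lie over the same point $z\in\Sigma^+$. Their signs $\sigma_l$ agree unless $y_l(z)=0$, that is, unless $z$ lies on a circle of colour $l$. So they are the same point of $\Sigma$, and $F$ is an embedding.

The linear span of $F(\Sigma)$ is invariant under each reflection $y_l\mapsto-y_l$, and no $y_l$ vanishes identically. Hence the span contains $\R^m$. Its projection to $\C^2$ is onto, because $F(\Sigma)$ converges to the Clifford torus in the Hausdorff distance. So $F$ is linearly full.

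Finally, the area density is $\frac12\delta^2W=\delta^2(1+O(\eps/\rho))$. The area of $\Sigma$ is therefore
$$2^m\,mN\delta_N^2\,(1+o(1))=2^{n-2}\pi^2\,(1+o(1)).$$
\qed

\subsection{Bibliographical remarks and summary}

Closing a free boundary surface by reflections goes back to Schwarz, and to Lawson \cite{La} in the sphere. Theorem~\ref{main} settles the question of dimension in Yau's problem. It gives no explicit threshold for $N$, and it does not determine the least possible genus. It also says nothing about pinching: the surfaces of \cite{ALRT} are almost hyperbolic, whereas the curvature of ours concentrates in the necks.

\section*{List of symbols}
\begin{tabular}{lll}
$p,\ r$ & $\partial f$ and its covariant derivative & section \ref{s1}\\
$P,\ g,\ G$ & chart of the twistor fibre and vertical derivative & \eqref{chart}\\
$X,\ \chi,\ y,\ a_j,\ c$ & coordinates near the Clifford torus, metric coefficients & \eqref{coord}\\
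$\eps,\ L,\ \rho$ & radius of the holes, $\log(1/\eps)$, distance to $\Lambda$ & section \ref{s2}\\
$\Omega,\ \Omega_0,\ \Sigma^+$ & quotients of $\tilde\Omega$ by $\Lambda,\ \Lambda_0,\ \Lambda_1$ & sections \ref{s2}, \ref{s4}\\
$u,\ Y,\ \beta,\ \psi,\ \delta,\ t$ & unknowns of the fixed point problem & \S\ref{unknowns}\\
$T$ & linear part of $Z$ & \eqref{T}
\end{tabular}

\end{document}
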